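\documentclass[a4paper,12pt]{amsart}
\usepackage{a4wide,amssymb,bm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\curl}{\operatorname{curl}}
\newcommand{\ddiv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dd}{\mathrm d}
\newcommand{\CT}{\mathcal T}
\newcommand{\CP}{\mathcal P}
\newcommand{\CA}{\mathcal A}
\newcommand{\CE}{\mathcal E}
\newcommand{\ba}{\bm a}
\newcommand{\bx}{\bm x}
\newcommand{\bu}{\bm u}
\newcommand{\bv}{\bm v}
\newcommand{\bw}{\bm w}
\newcommand{\bz}{\bm z}
\newcommand{\BE}{\bm E}
\newcommand{\BB}{\bm B}
\newcommand{\BG}{\bm G}
\newcommand{\BJ}{\bm J}
\newcommand{\BV}{\bm V}
\newcommand{\BX}{\bm X}
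\newcommand{\Hc}{\bm H_0(\curl,\Omega)}

\title[Exponential convergence of $hp$ edge elements in polyhedra]
{Discrete compactness and exponential convergence of $hp$ edge elements on anisotropic geometric meshes in polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Maxwell's equations in an arbitrary Lipschitz polyhedron, discretized by edge elements of degree $p$ on conforming meshes with $L$ geometric layers toward the corners and edges. The aspect ratios of these meshes grow exponentially with $L$. We prove that the discrete compactness property holds whenever $L$ and $p$ tend to infinity, so that no spurious modes appear. We also prove the anisotropic analytic regularity needed for approximation. Consequently, for $L=p$, the eigenvalues and eigenfunctions of a homogeneous cavity, as well as the time-harmonic fields generated by analytic currents, are computed with an error $C\exp(-bN^{1/5})$, where $N$ is the number of unknowns. The compactness proof folds each vertex patch of a colored mesh onto one tetrahedron.
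\end{abstract}

\maketitle

\section{Introduction}

The $hp$ finite element method can converge exponentially in spite of the singularities created by corners and edges. In three space dimensions, this requires geometric meshes whose cells become arbitrarily thin along the edges. For second-order elliptic problems, the error then decays as $\exp(-bN^{1/5})$ in the number $N$ of unknowns, see \cite{BG96,SSW13,SS18} and the regularity theory in \cite{CDN12}. For Maxwell's equations discretized by edge elements \cite{Ned80}, exponential convergence has long been seen in computations \cite{CL05,DK07}. It has been proved in polygons for nodal elements with weighted regularization \cite{CDS05}. To the best of our knowledge, no proof is available for edge elements in polyhedra.

Two obstacles stand in the way. The first is stability. Since the curl operator has an infinite-dimensional kernel, good approximation properties do not exclude spurious modes. Denoting by $\BV_n$ the edge element spaces and by $W_n$ their scalar potentials, one needs the discrete compactness property \cite{Kik89,CFR00,Bof10}: every sequence $\bv_n\in\BV_n$ with
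\begin{equation}\label{eq_dcp}
\|\bv_n\|+\|\curl\bv_n\|\le C,\qquad (\bv_n,\nabla\varphi)=0\quad\forall\varphi\in W_n,
\end{equation}
must have a subsequence converging in $\bm L^2$. In three dimensions, this is known for a fixed degree on algebraically graded anisotropic meshes \cite{Nic01,BCD05,Lom13}, and for growing degrees on a fixed affine mesh \cite{BCDDH11}. The $hp$ result of \cite{BCDD06} concerns rectangles in the plane. None of these results covers the situation behind the rate $N^{1/5}$, where the degree and the aspect ratio are both unbounded. The second obstacle is regularity. Maxwell fields are in general not in $\bm H^1$ \cite{CD00}, and one needs anisotropic analytic estimates for both the field and its curl, together with a commuting interpolant able to use them.

Our treatment of stability starts from the work of Chaumont-Frelet and Vohral\'ik \cite{CFV22}, which builds on \cite{BPS09,EV20}. They prove that constrained minimization in $\bm H(\curl)$ on a shape-regular vertex patch is stable uniformly in $p$. To do so, they visit the tetrahedra in a suitable order and transport fields from one to another by Piola mappings that respect a coloring of the vertices. We observe that this transport does not depend on what the discrete space looks like inside a tetrahedron. It suffices that all the tetrahedra carry copies of the same space, and this space may itself be built on a highly anisotropic submesh. On a barycentric subdivision, which is colored by construction, the question \eqref{eq_dcp} is then reduced to one tetrahedron with one singular corner and one singular edge. There, collapsed coordinates reveal a tensor-product structure.

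This paper has three aims: (i) to prove discrete compactness on a family of anisotropic geometric meshes that exists for every Lipschitz polyhedron; (ii) to prove that Maxwell fields are approximated exponentially well on these meshes; (iii) to deduce the rate $\exp(-bN^{1/5})$ for the eigenvalue and source problems. No assumption is made on the angles, the orientation of the faces, or the topology of the domain.

Section~\ref{sec_setting} introduces the meshes and the spaces, and Section~\ref{sec_results} states the results. Section~\ref{sec_prelim} gathers the tools common to both main proofs. Discrete compactness is established in Section~\ref{sec_compact} and exponential approximation in Section~\ref{sec_approx}. Statements called ``Proposition'' are taken from the literature.

\section{Setting}\label{sec_setting}

\subsection{Colored mesh}

Let $\Omega\subset\mathbb R^3$ be a bounded connected polyhedron with Lipschitz boundary. We fix a conforming tetrahedral mesh $\CT_0$ of $\Omega$. The union of the closed edges of $\CT_0$ is denoted by $\Sigma$. It contains all the edges and corners of $\Omega$.

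Let $\CT$ be the barycentric subdivision of $\CT_0$. Each $K\in\CT$ has vertices $\ba_0,\dots,\ba_3$, where $\ba_i$ is the barycenter of an $i$-dimensional simplex of $\CT_0$. We call $i$ the \emph{color} of the vertex $\ba_i$ and also of the face of $K$ opposite to $\ba_i$. Two tetrahedra sharing a vertex or a face assign it the same color. Note that $K\cap\Sigma=[\ba_0,\ba_1]$.

\subsection{Geometric meshes}

Let $Q:=(0,1)^3$. For $K\in\CT$, the collapsed coordinates \cite{Duf82} are given by
\begin{equation*}
F_K(r,s,t):=(1-r)\,\ba_0+r(1-s)\,\ba_1+rs(1-t)\,\ba_2+rst\,\ba_3 .
\end{equation*}
The sides $r=0$ and $s=0$ of $Q$ collapse onto $\ba_0$ and $[\ba_0,\ba_1]$. The sides
\[
r=1,\qquad s=1,\qquad t=1,\qquad t=0
\]
are mapped onto the faces of colors $0,1,2,3$, respectively, and we give them these colors. On the side of color $i$, $F_K$ does not involve $\ba_i$. Hence the maps of two neighbors coincide on the side corresponding to their common face.

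Fix $\sigma\in(0,1)$. For $L\ge1$, the geometric mesh of $[0,1]$ has the nodes $0,\sigma^L,\dots,\sigma,1$. We call $[0,\sigma^L]$ its \emph{terminal} interval. We partition $Q$ using this mesh in $r$ and in $s$, and a single interval in $t$. The images of these boxes under all the maps $F_K$ form a conforming mesh of $\Omega$. Its cells are hexahedra, except for those touching $\Sigma$, which are prisms, pyramids, or tetrahedra. The largest aspect ratio is of order $\sigma^{-L}$.

\subsection{Functional spaces}

We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the inner product and the norm of $L^2(\Omega)$ and $\bm L^2(\Omega)$. The spaces $H^1_0(\Omega)$ and $\Hc$ have their usual meaning, and
\[
a(\bu,\bv):=(\curl\bu,\curl\bv)+(\bu,\bv),\qquad \|\bv\|_{\curl}:=a(\bv,\bv)^{1/2}.
\]
We let $\BX:=\{\bv\in\Hc\mid\ddiv\bv=0\}$. The notation $A\lesssim B$ means $A\le CB$, where $C$ may depend on $\CT_0$ and $\sigma$ but never on $L$ or $p$. We write $A\simeq B$ if $A\lesssim B\lesssim A$.

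\subsection{Piecewise polynomial spaces}

Let $p\ge2$. We denote by $\CP_p$ the polynomials of degree at most $p$ on $[0,1]$. Let $G$ be the space of continuous piecewise polynomials of degree at most $p$ on the geometric mesh, and $G'$ the space of discontinuous ones of degree at most $p-1$. We set
\begin{align*}
\mathcal Q^0&:=G\otimes G\otimes\CP_p,\\
\mathcal Q^1&:=(G'\otimes G\otimes\CP_p)\times(G\otimes G'\otimes\CP_p)\times(G\otimes G\otimes\CP_{p-1}).
\end{align*}
The pullback of a vector field is $F_K^*\bv:=DF_K^T(\bv\circ F_K)$. With $h:=(L,p)$, the finite element spaces are
\begin{align*}
W_h&:=\{\varphi\in H^1_0(\Omega)\mid \varphi\circ F_K\in\mathcal Q^0\ \ \forall K\in\CT\},\\
\BV_h&:=\{\bv\in\Hc\mid F_K^*\bv\in\mathcal Q^1\ \ \forall K\in\CT\}.
\end{align*}
On every hexahedral cell, $\BV_h$ uses the standard N\'ed\'elec element of the first kind. On the cells touching $\Sigma$, it uses those collapsed N\'ed\'elec functions that have finite energy, see \eqref{eq_finite} below. Rational shape functions of this kind are familiar from pyramidal elements \cite{NP12}. We have $\nabla W_h\subset\BV_h$ and
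\begin{equation}\label{eq_dim}
N:=\dim\BV_h\lesssim L^2p^3 .
\end{equation}
We finally set $\BX_h:=\{\bv\in\BV_h\mid(\bv,\nabla\varphi)=0\ \forall\varphi\in W_h\}$ and $m_h:=\min(L,p)$.

Continuous piecewise polynomials of degree $p-1$ on $\CT$ that vanish on $\partial\Omega$ belong to $W_h$, and their vector-valued versions belong to $\BV_h$. Approximating smooth compactly supported functions by their Bernstein polynomials on each $K\in\CT$, we see that, as $m_h\to\infty$,
\begin{equation}\label{eq_density}
\min_{\varphi_h\in W_h}\|\nabla(\varphi-\varphi_h)\|\to0,\qquad
\min_{\bv_h\in\BV_h}\|\bv-\bv_h\|_{\curl}\to0
\end{equation}
for all $\varphi\in H^1_0(\Omega)$ and $\bv\in\Hc$.

\section{Main results}\label{sec_results}

We first recall the following result from \cite[Proposition~3.7]{ABDG98}.

\begin{proposition}[Sobolev regularity]\label{prop_abdg}
There is $\tau>1/2$ such that the fields of $\bm L^2(\Omega)$ with curl and divergence in $L^2$, and with either vanishing tangential trace or vanishing normal trace, are continuously embedded in $\bm H^\tau(\Omega)$.
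\end{proposition}

Our first theorem concerns stability. It is proved in Sections~\ref{sec_prelim} and~\ref{sec_compact}.

\begin{theorem}[Discrete compactness]\label{thm_dcp}
Let $\varepsilon$ be a bounded, measurable, symmetric, and uniformly positive definite matrix field on $\Omega$. Let $h_n=(L_n,p_n)$ with $m_{h_n}\to\infty$, and let $\bv_n\in\BV_{h_n}$ satisfy
\[
\sup_n\|\bv_n\|_{\curl}<\infty,\qquad(\varepsilon\bv_n,\nabla\varphi)=0\quad\forall\varphi\in W_{h_n}.
\]
Then a subsequence converges strongly in $\bm L^2(\Omega)$ to some $\bv\in\Hc$ with $\ddiv(\varepsilon\bv)=0$.
\end{theorem}

The second theorem concerns approximation. It is proved in Section~\ref{sec_approx}.

\begin{theorem}[Exponential approximation]\label{thm_approx}
Let $\kappa\in\mathbb R\setminus\{0\}$, let $\BJ$ be real analytic in a neighborhood of $\overline\Omega$, and let $\BE\in\Hc$ be any solution of
\begin{equation}\label{eq_maxwell}
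(\curl\BE,\curl\bv)-\kappa(\BE,\bv)=(\BJ,\bv)\qquad\forall\bv\in\Hc.
\end{equation}
Then there are $C,b>0$ such that, for all $L\ge1$ and $p\ge2$,
\[
\min_{\bv_h\in\BV_h}\|\BE-\bv_h\|_{\curl}\le Ce^{-b\,m_h}.
\]
\end{theorem}

We now draw the consequences. Let $\lambda_1\le\lambda_2\le\dots$ be the eigenvalues of the form $(\curl\cdot,\curl\cdot)$ with respect to $(\cdot,\cdot)$ on $\BX$, repeated according to multiplicity. Let $\lambda_{1,h}\le\lambda_{2,h}\le\dots$ be those on $\BX_h$. The spectrum computed on $\BV_h$ consists of the $\lambda_{j,h}$ and of the eigenvalue $0$ on $\nabla W_h$.

\begin{corollary}[Eigenvalue problem]\label{cor_eig}
For every $j$, we have $\lambda_{j,h}\to\lambda_j$ as $m_h\to\infty$. If $\lambda_j>0$, there are $C,b>0$ such that, for $m_h$ large enough,
\[
|\lambda_j-\lambda_{j,h}|\le Ce^{-2b\,m_h},\qquad \min_{\bu\in M_j}\|\bu-\bu_{j,h}\|_{\curl}\le Ce^{-b\,m_h}.
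\]
Here $M_j$ is the eigenspace of $\lambda_j$, and $\bu_{j,h}$ is any $\bm L^2$-normalized eigenfunction for $\lambda_{j,h}$. In particular, for $L=p$, both errors are bounded by $C\exp(-b'N^{1/5})$ with $b'>0$.
\end{corollary}

\begin{proof}
We follow the usual route \cite{Bof10}. For $\bm f\in\bm L^2(\Omega)$, define $T\bm f\in\BX$ and $T_h\bm f\in\BX_h$ by $a(T\bm f,\bv)=(\bm f,\bv)$ for all $\bv\in\BX$ and $a(T_h\bm f,\bv)=(\bm f,\bv)$ for all $\bv\in\BX_h$. These operators are self-adjoint and compact on $\bm L^2(\Omega)$. Their nonzero eigenvalues are $(1+\lambda_j)^{-1}$ and $(1+\lambda_{j,h})^{-1}$.

Let $m_{h_n}\to\infty$ and $\bm f_n\rightharpoonup\bm f$. By Theorem~\ref{thm_dcp}, a subsequence of $T_{h_n}\bm f_n$ converges to some $\bu\in\BX$, strongly in $\bm L^2(\Omega)$ and weakly in $\Hc$. Every $\bv\in\BX$ is a limit in $\Hc$ of fields in $\BX_{h_n}$. Indeed, take the approximations from \eqref{eq_density} and subtract their $\bm L^2$ projections onto $\nabla W_{h_n}$, which tend to zero since $\bv\perp\nabla W_{h_n}$. Thus $\bu=T\bm f$. As $T\bm f_n\to T\bm f$, we conclude that $T_h\to T$ in the operator norm of $\bm L^2(\Omega)$. This proves the first claim.

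Let $\lambda_j>0$ and $\bu,\bv\in M_j$ be normalized. Since $\ddiv\bu=0$, the equations defining $T\bu$ and $T_h\bu$ also hold for test functions in $\nabla H^1_0(\Omega)$ and $\nabla W_h$, respectively. Hence $T_h\bu$ is the $a$-orthogonal projection of $T\bu=\bu/(1+\lambda_j)$ onto $\BV_h$. Theorem~\ref{thm_approx}, applied with $\BJ=\bm 0$ to a basis of $M_j$, gives
\begin{gather*}
\|(T-T_h)\bu\|_{\curl}\le Ce^{-b\,m_h},\\
|((T-T_h)\bu,\bv)|=|a((T-T_h)\bu,(T-T_h)\bv)|\le Ce^{-2b\,m_h}.
\end{gather*}
By \cite[Theorems~7.1 and~7.3]{BO91}, the first quantity controls the $\bm L^2$ gap between the eigenspaces, and the eigenvalue error is controlled by the second quantity plus the square of the first. The estimate in $\|\cdot\|_{\curl}$ follows from
\[
\bu_{j,h}-\bu=(1+\lambda_{j,h})T_h(\bu_{j,h}-\bu)+\big((1+\lambda_{j,h})T_h-(1+\lambda_j)T\big)\bu,\qquad \bu\in M_j,
\]
and $\|T_h\bm f\|_{\curl}\le\|\bm f\|$. The last claim follows from \eqref{eq_dim}.
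\end{proof}

\begin{corollary}[Source problem]\label{cor_source}
Let $\kappa\ne0$ be different from all the $\lambda_j$. For $m_h$ large enough and every $\BJ\in\bm L^2(\Omega)$, the Galerkin approximation $\BE_h\in\BV_h$ of \eqref{eq_maxwell} exists, is unique, and satisfies
\[
\|\BE-\BE_h\|_{\curl}\le C\min_{\bv_h\in\BV_h}\|\BE-\bv_h\|_{\curl},
\]
with $C$ independent of $L$, $p$, and $\BJ$. If $\BJ$ is real analytic near $\overline\Omega$ and $L=p$, the error is bounded by $C\exp(-bN^{1/5})$ for some $C,b>0$.
\end{corollary}

\begin{proof}
In an $a$-orthonormal basis of $\BV_h$ made of discrete eigenfunctions, the form in \eqref{eq_maxwell} is diagonal. Its entries are $-\kappa$ and $(\lambda_{j,h}-\kappa)/(1+\lambda_{j,h})$. The $\lambda_{j,h}$ are ordered and converge to $\lambda_j$, and $\lambda_j\to\infty$. Hence the entries stay away from zero for large $m_h$. This is a uniform inf-sup condition, and we conclude with Theorem~\ref{thm_approx} and \eqref{eq_dim}.
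\end{proof}

\begin{remark}[Zero eigenvalues]
The multiplicity of $0$ among the $\lambda_j$ is the number of components of $\partial\Omega$ minus one. The gradients of continuous piecewise affine functions on $\CT$ that are constant on each such component belong to $\BV_h$. Therefore $\lambda_j=0$ implies $\lambda_{j,h}=0$.
\end{remark}

\begin{remark}[Scope]
Since Theorem~\ref{thm_dcp} allows for any $\varepsilon$, the convergence $\lambda_{j,h}\to\lambda_j$ holds with the same proof in heterogeneous media. The exponential rate is only proved here for a homogeneous medium. The results concern the meshes and spaces of Section~\ref{sec_setting}, and we make no claim for other geometric meshes, such as those with hanging nodes.
\end{remark}

\section{Detailed notation and preliminary results for the proofs}\label{sec_prelim}

\subsection{Norms in collapsed coordinates}

For a function $\varphi$ and a field $v=(v_r,v_s,v_t)$ on $Q$, we write $\dd\varphi:=(\partial_r\varphi,\partial_s\varphi,\partial_t\varphi)$ and $\dd v:=(b_{rs},b_{rt},b_{st})$, where
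\[
b_{rs}:=\partial_rv_s-\partial_sv_r,\qquad b_{rt}:=\partial_rv_t-\partial_tv_r,\qquad b_{st}:=\partial_sv_t-\partial_tv_s .
\]
The matrix $DF_K$ is the product of a polynomial matrix with constant nonzero determinant and of $\operatorname{diag}(1,r,rs)$. Therefore, for $v=F_K^*\bv$,
\begin{subequations}\label{eq_norms}
\begin{align}
\|\bv\|_{K}^2&\simeq\|v\|_1^2:=\int_Q\Big(r^2s\,v_r^2+s\,v_s^2+\frac{v_t^2}{s}\Big),\\
\|\curl\bv\|_{K}^2&\simeq\|\dd v\|_2^2:=\int_Q\Big(s\,b_{rs}^2+\frac{b_{rt}^2}{s}+\frac{b_{st}^2}{r^2s}\Big).
\end{align}
\end{subequations}
The reference spaces are
\[
\widehat W:=\{\varphi\in\mathcal Q^0\mid\|\dd\varphi\|_1<\infty\},\qquad
\widehat V:=\{v\in\mathcal Q^1\mid\|v\|_1+\|\dd v\|_2<\infty\}.
\]
Explicitly, $v\in\mathcal Q^1$ belongs to $\widehat V$ if and only if
\begin{equation}\label{eq_finite}
v_t=b_{rt}=b_{st}=0\ \text{ on }s=0,\qquad b_{st}=0\ \text{ on }r=0 .
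\end{equation}

\subsection{Tangential traces}

The trace of $v$ on a side of $Q$ consists of its two tangential components. For a set of colors $\Gamma\subset\{0,1,2,3\}$, we denote by $\widehat W_\Gamma$ and $\widehat V_\Gamma$ the subspaces with vanishing traces on the sides whose colors are in $\Gamma$. Clearly, $\dd\widehat W_\Gamma\subset\widehat V_\Gamma$.

\begin{lemma}[Gluing]\label{lem_glue}
A family $(v_K)_{K\in\CT}$ in $\widehat V$ is the family of pullbacks of a field of $\BV_h$ if and only if its traces agree on the interior faces of $\CT$ and vanish on the boundary faces. The same holds for $\widehat W$ and $W_h$.
\end{lemma}

\begin{proof}
Necessity is clear. Conversely, let $\bv$ be the corresponding field, extended by zero to $\mathbb R^3$. Away from the edges of $\CT$, its distributional curl is its piecewise curl, which is square integrable. By \eqref{eq_finite}, $|\bv|\le C_{\bv}/r$ on each $K$, so that $\bv\in\bm L^q$ for $2<q<3$. Let $\eta_\delta$ be a cut-off function that removes a $\delta$-neighborhood of the edges. Then $\int|\nabla\eta_\delta||\bv|\le C\delta^{-1}\delta^{2(1-1/q)}\to0$. Hence the curl has no part concentrated on the edges, and $\bv\in\Hc$. Scalar functions are bounded, and the same argument applies to them.
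\end{proof}

\subsection{Commuting interpolation}

On an interval $[x_0,x_1]$, let $I^1$ be the $L^2$ projection onto the polynomials of degree at most $p-1$, and let $(I^0f)(x):=f(x_0)+\int_{x_0}^xI^1f'$. Then $I^0$ preserves the values at both endpoints and the polynomials of degree at most $p$, and $(I^0f)'=I^1f'$. We apply these operators interval by interval.

We say that a component of $v$ or $\dd v$ has \emph{type $1$} in the variables that appear in its subscript and \emph{type $0$} in the others. The operator $I$ applies $I^k$ in each variable of type $k$. It maps into $\mathcal Q^1$, leaves $\mathcal Q^1$ invariant, and satisfies $\dd I=I\dd$. Moreover, the trace of $Iv$ on a side only depends on the trace of $v$ on that side.

We call $\chi:Q\to[0,1]$ a \emph{cut-off} if it is continuous, affine in each variable on each box, independent of $r$ for $r\le\sigma^L$, and independent of $s$ for $s\le\sigma^L$. We set
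\[
|\chi|_{\rm Lip}:=\sup_Q\Big(|\partial_r\chi|+\frac{|\partial_s\chi|}{r}+\frac{|\partial_t\chi|}{rs}\Big).
\]

\begin{lemma}[Discrete multiplication]\label{lem_mult}
Let $\chi$ be a cut-off with $|\chi|_{\rm Lip}<\infty$ and let $v\in\widehat V_\Gamma$. Then $I(\chi v)\in\widehat V_\Gamma$ and
\[
\|I(\chi v)\|_1\lesssim\|\chi v\|_1,\qquad\|\dd I(\chi v)\|_2\lesssim\|\dd v\|_2+|\chi|_{\rm Lip}\|v\|_1 .
\]
\end{lemma}

\begin{proof}
The operator $I^1$ is an $L^2$ contraction. Let $P_k$ be the Legendre polynomials on $[-1,1]$. The difference $P_{p+1}-P_{p-1}$ vanishes at $\pm1$ and has the derivative $(2p+1)P_p$, so that $I^0P_{p+1}=P_{p-1}$. Since $\|P_{p-1}\|_{L^2}\le\sqrt5\,\|P_{p+1}\|_{L^2}$, the operator $I^0$ is $L^2$-bounded on the polynomials of degree $p+1$, uniformly in $p$.

Multiplication by $\chi$ raises the degree in each variable by at most one. It does not raise the degree in $r$ or $s$ on the corresponding terminal interval, where $I^0$ and $I^1$ thus act as the identity. On any other interval, the powers of $r$ or $s$ in \eqref{eq_norms} vary at most by the factor $\sigma^{-2}$. Treating one variable at a time, we obtain $\|I(\chi v)\|_1\lesssim\|\chi v\|_1$ and $\|I\dd(\chi v)\|_2\lesssim\|\dd(\chi v)\|_2$. We conclude with the product rule.
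\end{proof}

\section{Proof of Theorem~\ref{thm_dcp}}\label{sec_compact}

\subsection{Plan of the proof}

Throughout this section, we fix a sequence $h_n$ with $m_{h_n}\to\infty$. An index $n$ on a space refers to $h_n$.

\begin{definition}[Reducible sequence]
A sequence $\bv_n\in\BV_n$ is reducible if, for every $\delta>0$, there are $\varphi_n\in W_n$ and a sequence $\bz_n$, relatively compact in $\bm L^2(\Omega)$, such that
\[
\limsup_n\|\bv_n-\nabla\varphi_n-\bz_n\|\le\delta .
\]
For $v_n\in\widehat V_{\Gamma,n}$, the definition is the same, with $\varphi_n\in\widehat W_{\Gamma,n}$ and the norm $\|\cdot\|_1$.
\end{definition}

Finite sums of reducible sequences are reducible. We will show that every sequence bounded in $\Hc$ is reducible. In one tetrahedron, we first subtract a gradient so that little is left near the singular edge and corner, and then treat the rest on a fixed box. Folding transfers the result to vertex patches, and a discrete partition of unity transfers it to $\Omega$.

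\subsection{Reducibility in one tetrahedron}

\begin{lemma}[Weighted gauge]\label{lem_gauge}
For every $\Gamma$ and $v\in\widehat V_\Gamma$, there is $\varphi\in\widehat W_\Gamma$ such that $z:=v-\dd\varphi$ satisfies
\begin{equation}\label{eq_gauge}
\|(rs)^{-1/2}z\|_1^2=\int_Q\Big(r\,z_r^2+\frac{z_s^2}{r}+\frac{z_t^2}{rs^2}\Big)\lesssim\|\dd v\|_2^2 .
\end{equation}
\end{lemma}

\begin{proof}
A bar denotes the mean value in $t$. We construct $\varphi\in\mathcal Q^0$ with the boundary conditions of $\Gamma$. The estimate \eqref{eq_gauge} then implies $\|\dd\varphi\|_1<\infty$. Note that $v_t$ vanishes on the sides $r=1$ and $s=1$ whenever their colors are in $\Gamma$. The same is then true of any function obtained from $v_t$ by integration in $t$.

{\bf Case 1.} Exactly one of the sides $t=0$ and $t=1$ has its color in $\Gamma$, say $t=0$. Let $\varphi:=\int_0^tv_t$. As $v_r=v_s=0$ on $t=0$, we have
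\[
z_r=-\int_0^tb_{rt},\qquad z_s=-\int_0^tb_{st},\qquad z_t=0 .
\]
Since $r\le1/s$ and $1/r\le1/(r^2s)$, \eqref{eq_gauge} follows from the Cauchy--Schwarz inequality.

{\bf Case 2.} Both sides have their colors in $\Gamma$. Let $\varphi:=\int_0^t(v_t-\bar v_t)$, which vanishes for $t=0$ and $t=1$. The boundary conditions give $\partial_r\bar v_t=\bar b_{rt}$ and $\partial_s\bar v_t=\bar b_{st}$, so that
\[
z_r=-\int_0^t(b_{rt}-\bar b_{rt}),\qquad z_s=-\int_0^t(b_{st}-\bar b_{st}),\qquad z_t=\bar v_t .
\]
The first two components are estimated as in Case~1. By \eqref{eq_finite}, $\bar v_t(r,0)=0$, and hence
\[
\bar v_t(r,s)^2\le\frac{s^2}{2}\int_0^1\frac{\bar b_{st}(r,s')^2}{s'}\,ds' .
\]
This bounds the last term in \eqref{eq_gauge}.

{\bf Case 3.} Neither side has its color in $\Gamma$. Let $\varphi_1$ be the antiderivative of $v_t$ in $t$ with $\bar\varphi_1=0$. Then
\[
v-\dd\varphi_1=(\bar v_r,\bar v_s,0)+(y_r,y_s,0),
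\]
where $\bar y_r=\bar y_s=0$, $\partial_ty_r=-b_{rt}$, and $\partial_ty_s=-b_{st}$. The Poincar\'e inequality in $t$ bounds $(y_r,y_s,0)$ as in Case~1. We next set
\[
\varphi_2(r,s):=-\int_s^1\bar v_s(r,s')\,ds'-\int_r^1\bar v_r(r',1)\,dr'\in G\otimes G .
\]
This function vanishes on $r=1$ if $0\in\Gamma$, and on $s=1$ if $1\in\Gamma$. A direct computation gives $(\bar v_r,\bar v_s,0)-\dd\varphi_2=(g,0,0)$ with $g:=\int_s^1\bar b_{rs}$. Since
\[
g(r,s)^2\le\log(1/s)\int_0^1s'\,\bar b_{rs}(r,s')^2\,ds'
\]
and the logarithm is integrable, $\varphi:=\varphi_1+\varphi_2$ satisfies \eqref{eq_gauge}.
\end{proof}

Away from the collapsed sides, the weights play no role, and the classical separation of variables applies. Related degree-robust bounds on tensor-product grids can be found in \cite{HL26}.

\begin{lemma}[Compactness on a fixed box]\label{lem_box}
Fix a box with a tensor-product mesh, and a set of its sides on which homogeneous essential conditions are imposed. Let $w_n$ be N\'ed\'elec fields of degree $p_n\to\infty$ on this mesh, bounded in the unweighted $\bm H(\curl)$ norm. Then there are continuous functions $\varphi_n$, piecewise of degree $p_n$ in each variable and with the same boundary conditions, such that $w_n-\dd\varphi_n$ is relatively compact in $\bm L^2$.
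\end{lemma}

\begin{proof}
We omit the index $n$. In each direction, consider the one-dimensional continuous finite element space with the relevant endpoint conditions. Let $(\theta_i)$ be an $L^2$-orthonormal basis of it with $\int\theta_i'\theta_j'=\mu_i^2\delta_{ij}$ and increasing $\mu_i\ge0$. We set $\eta_i:=\theta_i'/\mu_i$ if $\mu_i>0$, and $\eta_i:=0$ otherwise. If both endpoints carry a condition, we add one index for which $\theta_i:=0$, $\mu_i:=0$, and $\eta_i$ is the normalized constant. Then $\theta_i'=\mu_i\eta_i$ for all $i$, and the nonzero $\eta_i$ form an orthonormal basis of the piecewise polynomials of degree $p-1$.

Let $\dd\varphi$ be the $\bm L^2$ projection of $w$ onto the discrete gradients. With the indices $i,j,k$ referring to the three directions, we expand
\[
w-\dd\varphi=\sum_{i,j,k}\big(c_1\,\eta_i\theta_j\theta_k,\ c_2\,\theta_i\eta_j\theta_k,\ c_3\,\theta_i\theta_j\eta_k\big).
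\]
Here $c=(c_1,c_2,c_3)$ depends on $(i,j,k)$, and the coefficients of vanishing products are set to zero. Let $\mu:=(\mu_i,\mu_j,\mu_k)$. If $\theta_i\theta_j\theta_k\ne0$, then $\mu\cdot c=0$ by orthogonality to the gradients. If, say, $\theta_i=0$, then $\mu_i=c_2=c_3=0$, and again $\mu\cdot c=0$. Therefore
\[
\|\dd w\|_{\bm L^2}^2=\sum|\mu\times c|^2=\sum|\mu|^2|c|^2 .
\]
The modes with $|\mu|>M$ thus have a total norm of at most $\|\dd w\|_{\bm L^2}/M$. By the min-max principle, the number of the remaining modes is bounded independently of $n$. For each fixed $i$, $\theta_i$ converges in $H^1$, up to its sign, as $p_n\to\infty$, because it is the Galerkin approximation of an eigenfunction with a simple eigenvalue. Then $\eta_i$ converges in $L^2$ as well. The sum of the remaining modes is therefore relatively compact. As $M$ is arbitrary, the lemma follows.
\end{proof}

\begin{lemma}[Reducibility in one tetrahedron]\label{lem_tet}
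For every $\Gamma$, each sequence $v_n\in\widehat V_{\Gamma,n}$ with $\|v_n\|_1+\|\dd v_n\|_2$ bounded is reducible.
\end{lemma}

\begin{proof}
Let $z_n=v_n-\dd\varphi_n\in\widehat V_{\Gamma,n}$ be given by Lemma~\ref{lem_gauge}. Fix $\ell\ge1$ and consider $n$ so large that $L_n>\ell$. Let $\zeta$ be continuous, equal to $0$ on $[0,\sigma^{\ell+1}]$, equal to $1$ on $[\sigma^\ell,1]$, and affine in between. Both $\chi:=\zeta(r)\zeta(s)$ and $1-\chi$ are cut-offs, with a finite seminorm depending on $\ell$. We split
\[
z_n=I((1-\chi)z_n)+w_n,\qquad w_n:=I(\chi z_n).
\]
Since $rs\le\sigma^\ell$ on the support of $1-\chi$, Lemma~\ref{lem_mult} and \eqref{eq_gauge} give
\begin{equation}\label{eq_tip}
\|I((1-\chi)z_n)\|_1\lesssim\sigma^{\ell/2}\|\dd v_n\|_2,
\end{equation}
with a constant independent of $\ell$.

The field $w_n$ vanishes outside the box $Q_\ell:=(\sigma^{\ell+1},1)^2\times(0,1)$, so its traces vanish on the sides $r=\sigma^{\ell+1}$ and $s=\sigma^{\ell+1}$. The mesh of $Q_\ell$ does not depend on $n$, and the weights in \eqref{eq_norms} are bounded above and below on $Q_\ell$. By Lemma~\ref{lem_mult}, $w_n$ is bounded in $\bm H(\curl,Q_\ell)$. Lemma~\ref{lem_box} yields potentials $\varphi_n'$ whose extensions by zero belong to $\widehat W_{\Gamma,n}$, and for which $w_n-\dd\varphi_n'$ is relatively compact. We conclude by choosing $\ell$ large in \eqref{eq_tip}.
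\end{proof}

\subsection{Enumeration of a vertex patch}

Let $\ba$ be a vertex of $\CT$, of any color, and let $\CT_{\ba}$ be the set of the tetrahedra containing it. Their faces opposite to $\ba$ triangulate a sphere if $\ba\in\Omega$ and a disk if $\ba\in\partial\Omega$. Such triangulations are shellable \cite{DK78}. This gives the following enumeration, which for interior patches is the one of \cite[Lemma~B.1]{EV20} and \cite[Proposition~6.1]{CFV22}.

\begin{proposition}[Patch enumeration]\label{prop_enum}
The elements of $\CT_{\ba}$ can be enumerated as $K_1,\dots,K_k$ with the following property. Let $S_1:=K_1$ and, for $j>1$, let $S_j$ be the intersection of the faces that $K_j$ shares with $K_1,\dots,K_{j-1}$. Then $S_j$ is a simplex containing $\ba$, no face containing $S_j$ lies on $\partial\Omega$, and all the tetrahedra containing $S_j$ are among $K_1,\dots,K_j$.
\end{proposition}

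Indeed, in a shelling, the triangles preceding the $j$-th one form a disk, which meets it along one, two, or three sides. In the first case, $S_j$ is an interior face. In the second, $K_j$ closes the loop around the edge $S_j$. In the third, $K_j$ closes the sphere and $S_j=\{\ba\}$.

\subsection{Folding of a vertex patch}

Let $\Gamma_j$ be the set of the colors of the vertices of $S_j$. Equivalently, $\Gamma_j$ collects the colors of those faces of $K_j$ that are not shared with $K_1,\dots,K_{j-1}$. For $v\in\widehat V_{\Gamma_j}$, let $\CE_jv$ be the field whose pullback is $v$ on every tetrahedron containing $S_j$ and zero on all the others.

We claim that $\CE_jv\in\BV_h$. Let $K\supset S_j$. On the faces of $K$ with colors in $\Gamma_j$, the trace is zero. Any other face of $K$ contains $S_j$, so it is shared with another tetrahedron containing $S_j$, and the two traces agree. Lemma~\ref{lem_glue} proves the claim. In the same way, $\CE_j$ maps $\widehat W_{\Gamma_j}$ into $W_h$, and
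\begin{equation}\label{eq_Ej}
\nabla\CE_j\varphi=\CE_j\dd\varphi,\qquad\|\CE_jv\|\lesssim\|v\|_1,\qquad\|\curl\CE_jv\|\lesssim\|\dd v\|_2 .
\end{equation}

The next lemma is our version of the sweep in \cite[Section~6]{CFV22}. Its combinatorial content is also familiar from the theory of balanced shellable complexes \cite{Gar80}.

\begin{lemma}[Folding]\label{lem_fold}
Let $\bv\in\BV_h$ vanish outside the tetrahedra of $\CT_{\ba}$. Then
\[
\bv=\sum_{j=1}^k\CE_jv^j\quad\text{with}\quad v^j\in\widehat V_{\Gamma_j},\qquad\|v^j\|_1+\|\dd v^j\|_2\lesssim\|\bv\|_{\curl}.
\]
\end{lemma}

\begin{proof}
We go through the patch backward, starting from $\bv^k:=\bv$. Suppose that $\bv^j\in\BV_h$ vanishes outside $K_1\cup\dots\cup K_j$. A face of $K_j$ with color in $\Gamma_j$ either lies on $\partial\Omega$ or borders a tetrahedron on which $\bv^j$ vanishes. Hence $v^j:=F_{K_j}^*\bv^j$ belongs to $\widehat V_{\Gamma_j}$. By Proposition~\ref{prop_enum}, the field $\bv^{j-1}:=\bv^j-\CE_jv^j\in\BV_h$ vanishes outside $K_1\cup\dots\cup K_{j-1}$. We end with $\bv^0=\bm 0$. The bounds follow from \eqref{eq_norms} and \eqref{eq_Ej}, since $k$ only depends on $\CT_0$.
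\end{proof}

\subsection{Proof of Theorem~\ref{thm_dcp}}

\begin{proof}[Proof of Theorem~\ref{thm_dcp}]
{\bf Step 1.} We split $\bv_n$ into patch contributions. With $\xi(x):=\max(x-\sigma,0)/(1-\sigma)$, let
\[
\chi_0:=1-\xi(r),\quad\chi_1:=\xi(r)(1-\xi(s)),\quad\chi_2:=\xi(r)\xi(s)(1-t),\quad\chi_3:=\xi(r)\xi(s)\,t .
\]
These are cut-offs with $|\chi_i|_{\rm Lip}\lesssim1$ and $\sum_i\chi_i=1$. Moreover, $\chi_i$ vanishes on the side of color $i$.

For a vertex $\ba$ of color $i$, let $\bv_n^{\ba}$ be the field with the pullback $I(\chi_iF_K^*\bv_n)$ on each $K\in\CT_{\ba}$, and zero elsewhere. Its traces vanish on the faces opposite to $\ba$. On the faces containing $\ba$, they agree or vanish whenever those of $\bv_n$ do. By Lemmas~\ref{lem_glue} and~\ref{lem_mult},
\[
\bv_n^{\ba}\in\BV_n,\qquad\|\bv_n^{\ba}\|_{\curl}\lesssim\|\bv_n\|_{\curl},\qquad\sum_{\ba}\bv_n^{\ba}=\bv_n .
\]

{\bf Step 2.} Lemma~\ref{lem_fold} writes $\bv_n^{\ba}$ as a sum of terms $\CE_jv_n^j$. Each sequence $v_n^j$ is reducible by Lemma~\ref{lem_tet}. By \eqref{eq_Ej}, so is $\CE_jv_n^j$. Hence $\bv_n$ is reducible.

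{\bf Step 3.} Pass to a subsequence such that $\bv_n\rightharpoonup\bv$ in $\Hc$. By \eqref{eq_density}, $(\varepsilon\bv,\nabla\varphi)=0$ for all $\varphi\in H^1_0(\Omega)$. Given $\delta>0$, let $\varphi_n$ and $\bz_n$ be as in the definition of reducibility. Since $(\varepsilon(\bv_n-\bv),\nabla\varphi_n)=0$, we have
\[
(\varepsilon(\bv_n-\bv),\bv_n-\bv)=(\varepsilon(\bv_n-\bv),\bv_n-\nabla\varphi_n-\bz_n)+(\varepsilon(\bv_n-\bv),\bz_n-\bv).
\]
The last term tends to zero, as it pairs a weakly null sequence with a relatively compact one. The upper limit of the first term on the right is at most $C\delta$, with $C$ independent of $\delta$. Therefore $\bv_n\to\bv$ in $\bm L^2(\Omega)$.
\end{proof}

\section{Proof of Theorem~\ref{thm_approx}}\label{sec_approx}

\subsection{Plan of the proof}

Let $\BB:=\curl\BE$ and $\rho(\bx):=\dist(\bx,\Sigma)$. In this section, the constants may also depend on $\kappa$, $\BJ$, and $\BE$. As $K\cap\Sigma=[\ba_0,\ba_1]$ and all the sets involved are polyhedral,
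\begin{equation}\label{eq_rho}
\rho(F_K(r,s,t))\simeq rs .
\end{equation}
We first show that $\BE$ and $\BB$ are analytic at the scale $\rho$ in all directions. We then show that they are analytic at the larger scale $r$ along the rays issued from $\ba_0$. Finally, we build a commuting interpolant adapted to these estimates.

\subsection{Isotropic analytic estimates}

\begin{lemma}[Analyticity at the scale $\rho$]\label{lem_iso}
There are $\gamma_0\in(0,1)$ and $c>0$ such that, for every $\bx\in\overline\Omega\setminus\Sigma$, the fields $\BE$ and $\BB$ extend holomorphically to the complex ball of center $\bx$ and radius $c\rho(\bx)$, where $|\BE|+|\BB|\lesssim\rho(\bx)^{-\gamma_0}$.
\end{lemma}

\begin{proof}
From \eqref{eq_maxwell}, we have $\ddiv\BE=-\kappa^{-1}\ddiv\BJ$, $\curl\BB=\kappa\BE+\BJ$, and
\begin{equation}\label{eq_helm}
-\Delta\BE-\kappa\BE=\BJ+\kappa^{-1}\nabla\ddiv\BJ\quad\text{in }\Omega .
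\end{equation}
The field $\BB$ is divergence-free with vanishing normal trace. By Proposition~\ref{prop_abdg} and the Sobolev embedding, $\BE,\BB\in\bm L^q(\Omega)$ for some $q>3$. We set $\gamma_0:=3/q$.

For $c_1$ small enough, the ball of center $\bx$ and radius $c_1\rho(\bx)$ meets at most one boundary face of $\CT_0$, because two such faces can only intersect within $\Sigma$. Let $H$ be the plane of this face, or any plane through $\bx$ if there is no such face, and let $\bm n$ be its unit normal. The Cauchy--Kovalevskaya theorem provides a solution $\BE^0$ of \eqref{eq_helm} with
\[
\BE^0=\bm 0,\qquad\partial_{\bm n}\BE^0=-\kappa^{-1}(\ddiv\BJ)\,\bm n\quad\text{on }H .
\]
For $c_1$ small, $\BE^0$ is holomorphic and bounded on a complex ball around $\bx$, with a radius and a bound independent of $\bx$. The difference $\BG:=\BE-\BE^0$ solves $\Delta\BG+\kappa\BG=\bm 0$ in the part of the real ball inside $\Omega$.

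If the ball meets $\partial\Omega$, then $\BG\times\bm n=\bm 0$ on $H$, and $\ddiv\BG$ is smooth and vanishes on $H$. We extend the tangential components of $\BG$ oddly and the normal component evenly across $H$. The extension has its curl and divergence in $L^2$. Its curl has even tangential components, and so lies in $\bm H(\curl)$. Its divergence is odd and lies in $H^1$. Hence $\Delta\BG=\nabla\ddiv\BG-\curl\curl\BG$ has no part concentrated on $H$.

In all cases, $\BG$ and $\curl\BG$ solve the homogeneous Helmholtz equation in a ball of center $\bx$ and radius comparable to $\rho(\bx)$, and their $\bm L^q$ norms there are uniformly bounded. The interior analytic estimates for this equation give the extension and the bound $\rho(\bx)^{-3/q}$.
\end{proof}

\subsection{Analytic estimates along rays}

The next proof uses a complex deformation of the domain, in the spirit of the dilation method of Aguilar and Combes \cite{AC71}.

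\begin{lemma}[Analyticity along rays]\label{lem_ray}
There are $\gamma\in(\gamma_0,1)$ and $c>0$ with the following property. Let $K\in\CT$, let $\ba$ be its vertex of color $0$, let $\bx\in K\setminus\Sigma$, and let $\bm U$ be $\BE$ or $\BB$. Then
\[
u(z,\bx):=\bm U\big(\ba+(1+z)(\bx-\ba)\big),
\]
defined for small real $z$, extends holomorphically to $|z|<c$, where $|u(z,\bx)|\lesssim\rho(\bx)^{-\gamma}$.
\end{lemma}

\begin{proof}
{\bf Step 1.} We deform the domain. Let $\psi$ be the hat function of the vertex $\ba$ on the mesh $\CT_0$, and let
\[
\Phi_z(\bx):=\bx+z\min(1,4\psi(\bx))\,(\bx-\ba).
\]
For small real $z$, $\Phi_z$ reparametrizes increasingly each segment joining $\ba$ to the opposite face of a tetrahedron of $\CT_0$, and fixes its endpoints. It is the identity on the other tetrahedra. Thus $\Phi_z$ is a uniformly bilipschitz map of $\overline\Omega$ onto itself that preserves $\Sigma$. As $\psi\ge1/4$ on $K$, it is the dilation of center $\ba$ and ratio $1+z$ on $K$.

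The field $\BE_z:=D\Phi_z^T(\BE\circ\Phi_z)$ belongs to $\Hc$. By a change of variables,
\[
\langle\mathcal M_z\BE_z,\bv\rangle:=(A_z^{-1}\curl\BE_z,\curl\bv)-\kappa(A_z\BE_z,\bv)=(\BJ_z,\bv)\qquad\forall\bv\in\Hc,
\]
where
\[
A_z:=\det(D\Phi_z)\,D\Phi_z^{-1}D\Phi_z^{-T},\qquad\BJ_z:=\det(D\Phi_z)\,D\Phi_z^{-1}(\BJ\circ\Phi_z).
\]

{\bf Step 2.} We let $z$ be complex. The map $\Phi_z$ is affine in $z$ and $\BJ$ is analytic near $\overline\Omega$. Hence $A_z$, $A_z^{-1}$, and $\BJ_z$ are holomorphic near $z=0$ with values in $L^\infty$, and so is $\mathcal M_z$ as an operator from the complexified space $\Hc$ to its dual.

Since $\kappa\ne0$, the kernel of $\mathcal M_0$ is finite-dimensional, and possibly trivial. Adding the $\bm L^2$ projection onto this kernel makes $\mathcal M_0$ invertible. We approximate an orthonormal basis of the kernel in $\bm L^2(\Omega)$ by smooth compactly supported fields $\bw_i$. For close enough approximations, $\mathcal M_0+\mathcal R$ is invertible, where $\mathcal R:=\sum_i(\cdot,\bw_i)\bw_i$. For small real $z$, we thus have
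\[
\BE_z=(\mathcal M_z+\mathcal R)^{-1}(\BJ_z+\mathcal R\BE_z).
\]
By \eqref{eq_helm}, $\BE$ is real analytic in $\Omega$, and in particular near the supports of the $\bw_i$. Therefore $\mathcal R\BE_z$ is holomorphic near $z=0$. The identity above then extends $\BE_z$ holomorphically to a disk $|z|\le z_0<1$, with values in $\Hc$. On $K$, $u(z,\cdot)$ equals $(1+z)^{-1}\BE_z$ or $(1+z)^{-2}\curl\BE_z$. So $z\mapsto u(z,\cdot)$ is holomorphic on this disk with values in $\bm L^2(K)$.

{\bf Step 3.} We pass to pointwise bounds. Let $u_k(\bx)$ be the Chebyshev coefficients of $u(\cdot,\bx)$ on $[-z_0/4,z_0/4]$. By Step~2 and Lemma~\ref{lem_iso},
\[
\|u_k\|_{\bm L^2(K)}\lesssim4^{-k},\qquad|u_k(\bx)|+\rho(\bx)|\nabla u_k(\bx)|\lesssim\rho(\bx)^{-\gamma_0}.
\]
Write $\rho=\rho(\bx)$ and let $\delta\le\rho/2$. Comparing $u_k(\bx)$ with its mean over the points of $K$ within the distance $\delta$ of $\bx$, we get $|u_k(\bx)|\lesssim\delta\rho^{-\gamma_0-1}+\delta^{-3/2}4^{-k}$. The choice $\delta=4^{-2k/5}\rho/2$ yields $|u_k(\bx)|\lesssim\rho^{-3/2}4^{-2k/5}$. Taking a geometric mean with the bound $\rho^{-\gamma_0}$, we find
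\[
|u_k(\bx)|\lesssim\rho^{-\gamma}4^{-2\vartheta k/5},\qquad\gamma:=(1-\vartheta)\gamma_0+\tfrac32\vartheta .
\]
We fix $\vartheta>0$ so small that $\gamma<1$. The Chebyshev series then converges on a fixed complex neighborhood of $z=0$, with the required bound.
\end{proof}

\subsection{Regularity in collapsed coordinates}

\begin{definition}[Weighted analytic classes]
A function $f$ on $(0,1]^2\times[0,1]$ belongs to $\CA(\beta,\beta')$ if there are $c,C>0$ such that, around each point $(r,s,t)$, $f$ extends holomorphically to the polydisk with radii $(cr,cs,c)$ and is bounded there by $Cr^\beta s^{\beta'}$.
\end{definition}

By Cauchy's estimates, $\partial_r$ lowers $\beta$ by one, $\partial_s$ lowers $\beta'$ by one, and $\partial_t$ preserves the class. If $\beta'>-1$, then $\int_0^sf=s\int_0^1f(r,\tau s,t)\,d\tau$ belongs to $\CA(\beta,\beta'+1)$.

\begin{lemma}[Anisotropic analytic regularity]\label{lem_reg}
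Let $\alpha:=1-\gamma\in(0,1)$, $K\in\CT$, $e:=F_K^*\BE$, and $(b_{rs},b_{rt},b_{st}):=\dd e$. Then $e_r=g+\tilde e_r$, where $g\in\CA(\alpha-1,0)$ only depends on $r$, and
\begin{equation}\label{eq_classes}
\begin{aligned}
\tilde e_r&\in\CA(\alpha-1,\alpha),& e_s&\in\CA(\alpha,\alpha-1),& e_t&\in\CA(\alpha,\alpha),\\
b_{rs}&\in\CA(\alpha,\alpha-1),& b_{rt}&\in\CA(\alpha,\alpha),& b_{st}&\in\CA(\alpha+1,\alpha).
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
Let $f$ be a Cartesian component of $\BE\circ F_K$ or $\BB\circ F_K$. Changing $s$ by $cs$, or $t$ by $c$, moves $F_K$ by $O(crs)$. Replacing $r$ by $(1+z)r$ is the dilation of Lemma~\ref{lem_ray}. By \eqref{eq_rho} and Lemmas~\ref{lem_iso} and~\ref{lem_ray}, $f$ thus extends holomorphically in each variable separately, to disks of radii $cr$, $cs$, and $c$, with the bound $C(rs)^{\alpha-1}$.

Joint analyticity follows from Bernstein's classical argument. Consider a real box with sides $c'r$, $c's$, $c'$ containing the point $(r,s,t)$, with $c'$ small. The tensor Chebyshev coefficients of $f$ on this box are bounded by $C(rs)^{\alpha-1}2^{-\max(i,j,k)}$, and hence by $C(rs)^{\alpha-1}2^{-(i+j+k)/3}$. Summing the series on a small polyellipse shows that $f\in\CA(\alpha-1,\alpha-1)$.

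The vectors $\partial_rF_K$, $\partial_sF_K/r$, and $\partial_tF_K/(rs)$ are polynomial. Since $e_s=(\BE\circ F_K)\cdot\partial_sF_K$, $b_{rs}=(\BB\circ F_K)\cdot(\partial_rF_K\times\partial_sF_K)$, and so on, we obtain $e_r\in\CA(\alpha-1,\alpha-1)$ and the last five claims in \eqref{eq_classes}. Next,
\[
\partial_se_r=\partial_re_s-b_{rs}\in\CA(\alpha-1,\alpha-1),
\]
so that $\tilde e_r:=\int_0^s\partial_se_r$ belongs to $\CA(\alpha-1,\alpha)$. The function $g:=e_r-\tilde e_r$ does not depend on $s$. Evaluating it at $s=1$ shows that $g\in\CA(\alpha-1,0)$. Finally, $\partial_tg=\partial_re_t-b_{rt}-\partial_t\tilde e_r$ tends to zero as $s\to0$. Hence $\partial_tg=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm_approx}}

\begin{proof}[Proof of Theorem~\ref{thm_approx}]
{\bf Step 1.} We define the interpolant. Let $\omega:=\sigma^L$. For a function $f$ of one variable, let $R^0f$ and $R^1f$ be equal to $f$ on $(\omega,1]$, and set, for $x\in[0,\omega]$,
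\[
(R^0f)(x):=f(0)+\big(f(\omega)-f(0)\big)\frac{x^2}{\omega^2},\qquad
(R^1f)(x):=\frac{2x}{\omega^2}\int_0^\omega f .
\]
Then $(R^0f)'=R^1f'$ for absolutely continuous $f$. Let $R$ apply $R^k$ in each of the variables $r$ and $s$ in which a component has type $k$.

Let $f\in\CA(\beta,\beta')$ be one of the six functions in \eqref{eq_classes}, with $\tilde e_r$ regarded as an $r$-component. In each of the variables $r$ and $s$, its exponent satisfies
\begin{equation}\label{eq_exponents}
0<\text{exponent}\le2\ \text{ for type }0,\qquad-1<\text{exponent}\le1\ \text{ for type }1 .
\end{equation}
Thus the values at $0$ needed by $R^0$ are zero, and the integrals needed by $R^1$ converge. The function $g$ is integrable in $r$ and is left unchanged by the operators in $s$ and $t$. So $Re$ and $R\dd e$ are well defined. The first derivatives of $e$ that occur in $\dd e$ are integrable in their variables of type $1$ and vanish at $0$ in their variables of type $0$ among $r$ and $s$. Consequently, $\dd Re=R\dd e$. We set
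\[
\Pi e:=IRe\in\mathcal Q^1,\qquad\text{so that}\qquad\dd\Pi e=IR\dd e .
\]

{\bf Step 2.} We show that, for each such $f$, pointwise in $Q$,
\begin{equation}\label{eq_pointwise}
|Rf|\lesssim r^\beta s^{\beta'},\qquad|Rf-IRf|\lesssim e^{-bp}\,r^\beta s^{\beta'},
\end{equation}
with $b>0$ independent of $L$ and $p$.

Consider first a box that is terminal neither in $r$ nor in $s$. There, $Rf=f$ and the weight $r^\beta s^{\beta'}$ is equivalent to a constant. After scaling the box to $[-1,1]^3$, $f$ is holomorphic on a fixed polyellipse and bounded there by a multiple of the weight. Its Chebyshev coefficients therefore decay geometrically. The operators $I^0$ and $I^1$ reproduce the Chebyshev polynomials of degree $k<p$. They map those of any degree $k$ to functions bounded by $C(1+k)^2$, uniformly in $p$. Summing over the multi-indices with an entry at least $p$ gives \eqref{eq_pointwise}.

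Consider next a box that is terminal in $r$ only. There, $Rf=(r/\omega)^\nu f_1(s,t)$, where
\[
\nu=2,\quad f_1=f(\omega,\cdot,\cdot)\quad\text{for type }0,\qquad
\nu=1,\quad f_1=\frac2\omega\int_0^\omega f\,dr\quad\text{for type }1 .
\]
The function $f_1$ is holomorphic at the same scales as $f$, with the bound $C\omega^\beta s^{\beta'}$. Since $p\ge2$, $I$ leaves the factor $(r/\omega)^\nu$ unchanged, and the previous argument applies to $f_1$. By \eqref{eq_exponents}, $\beta\le\nu$, so that $(r/\omega)^\nu\omega^\beta\le r^\beta$. This gives \eqref{eq_pointwise}. The boxes that are terminal in $s$, or in both variables, are treated by the same factorization. The argument in the single variable $r$ also gives \eqref{eq_pointwise} for $g$, with the weight $r^{\alpha-1}$.

{\bf Step 3.} We sum up. For each component, the square of its weight in \eqref{eq_pointwise}, multiplied by its weight in \eqref{eq_norms}, is at most $r^{2\alpha}s^{2\alpha-1}$. This function is integrable on $Q$, so that $\Pi e\in\widehat V$. As $f-Rf$ vanishes when $\min(r,s)>\omega$, we obtain
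\[
\|e-\Pi e\|_1^2+\|\dd(e-\Pi e)\|_2^2\lesssim\int_{\min(r,s)<\omega}r^{2\alpha}s^{2\alpha-1}+e^{-2bp}\lesssim\sigma^{2\alpha L}+e^{-2bp}.
\]

{\bf Step 4.} It remains to check conformity. The field $\BE$ is smooth on $\overline\Omega\setminus\Sigma$ and has a vanishing tangential trace on $\partial\Omega$. Hence the traces of the fields $F_K^*\BE$ agree on the interior faces of $\CT$ and vanish on the boundary faces. The trace of $\Pi e$ on a colored side of $Q$ only depends on the trace of $e$ on that side, through a formula that is the same for all $K$. By Lemma~\ref{lem_glue}, the fields $\Pi F_K^*\BE$ are the pullbacks of some $\bv_h\in\BV_h$. Step~3 and \eqref{eq_norms} give
\[
\|\BE-\bv_h\|_{\curl}\lesssim\sigma^{\alpha L}+e^{-bp},
\]
which is the desired estimate.
\end{proof}

\end{document}
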